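\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\title[Crystals with line defects and interfaces]{Absence of singular continuous spectrum and resonances for crystals with line defects and interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A periodic elliptic operator with a periodic defect of any codimension, such as a line defect or an interface of two crystals, is shown to have no singular continuous spectrum. For waveguides with a junction or an impurity, and for a class of interfaces with an impurity, the resolvent is continued meromorphically across the real axis outside a closed countable set. The proofs use periodic complex distortions in the Fourier space which preserve the Bloch fibration along the defect.
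\end{abstract}

\section{Introduction}
The subject of this paper is the operator
\[
P=\varepsilon^{-1}(D\cdot GD+V),\quad D=-i\nabla,\qquad\text{on } L^2(\R^d;\C^N,\varepsilon\,dX),
\]
for a crystal with an extended defect. We write $X=(x,y)\in\R^m\times\R^n$ with $m,n\ge1$, and the defect lies along $y=0$. The coefficients are bounded measurable Hermitian matrices, $G$ of size $dN$ and $V,\varepsilon$ of size $N$. We suppose $G,\varepsilon\ge c>0$ and define $P$ by its quadratic form on $H^1$.

Let $\mathcal A(\R^q)$ be the class of functions with a bounded holomorphic extension to $\{z\in\C^q\mid|\im z|<K\langle\re z\rangle\}$ for some $K>0$. Let $\mathcal A_0(\R^q)$ consist of those whose extension is $O(\langle\re z\rangle^{-\mu})$ for some $\mu>0$.

\begin{assumption}\label{ass-1}
Each entry $F$ of $G$, $V$ and $\varepsilon$ can be written as
\[
F(X)=F_{\rm b}(X)+F_{\rm e}(X)+\sum_{j=1}^Js_j(X)W_j(y),\qquad J\ge0.
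\]
The functions $F_{\rm b}$ and $s_j$ are bounded and $\Z^d$-periodic, and $W_j\in\mathcal A_0(\R^n)$. The function $F_{\rm e}$ is $\Z^m$-periodic in $x$, and $|F_{\rm e}|\le Ce^{-\alpha|y|}$ for some $\alpha>0$. If $n=1$, we also allow $F_{\rm b}=F_+1_{y>0}+F_-1_{y<0}$ with bounded $\Z^d$-periodic $F_\pm$.
\end{assumption}

The basic example is a periodic medium which is modified periodically inside a tube or a slab. A crystal filling a half space, and an interface of two commensurate crystals, are also included. The $W_j$ allow long-range tails such as $\langle y\rangle^{-\mu}$. An arbitrary lattice, with a defect along an arbitrary lattice subspace, is brought to this form by a linear change of variables.

A basic question about such media is whether the spectrum is absolutely continuous. It has two parts, concerning eigenvalues and singular continuous spectrum. We settle the second part, with no condition on the band structure.

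\begin{thm}\label{thm-1}
If Assumption~\ref{ass-1} holds, then $P$ has no singular continuous spectrum.
\end{thm}

\begin{remark}
We do not prove the absence of eigenvalues. Hoang and Radosz \cite{HR} proved it for planar photonic crystal waveguides $-\varepsilon^{-1}\Delta$, where a doubly periodic $\varepsilon$ is modified periodically in a strip. For the operators treated there, the spectrum is therefore purely absolutely continuous.
\end{remark}

\begin{remark}
Our results apply to the Maxwell operator $\curl\kappa\curl$ on divergence free fields in $\R^3$, where $\kappa\ge c$ is the inverse permittivity and $0<c\le1$. Indeed, the orthogonal sum of this operator and of $-\Delta$ on gradients has the quadratic form
\[
(\curl u,(\kappa-c)\curl u)+(1-c)\|\dv u\|^2+c\|\nabla u\|^2 .
\]
\end{remark}

We next break the periodicity along the defect.

\begin{assumption}\label{ass-2}
There are two operators $P^L$, $P^R$ satisfying Assumption~\ref{ass-1} whose coefficients differ only in the terms $F_{\rm e}$. Each entry of the coefficients of $P$ is
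\[
F=F^L1_{x_1<0}+F^R1_{x_1>0}+F_{\rm c}+\sum_{j=1}^{J'}t_j(X)Z_j(X),
\]
where $|F_{\rm c}|\le Ce^{-\alpha|X|}$, the $t_j$ are bounded and $\Z^d$-periodic, and $Z_j\in\mathcal A_0(\R^d)$. In addition, one of the following holds.
\begin{itemize}
\item[(a)] $m=1$.
\item[(b)] $n=1$, $P^L=P^R$ and $J=0$. For every $(k,E)\in\R^m\times\R$ there is $\eta\in\R$ such that $E$ is not a Bloch eigenvalue of either bulk crystal at the quasimomentum $(k,\eta)$.
\end{itemize}
\end{assumption}

Case (a) contains a waveguide with an impurity, a semi-infinite waveguide, and a junction of two waveguides along one line. Case (b) describes an impurity near a surface or an interface. Its last condition holds when $N=1$ and $G$ is a constant rational matrix (see Remark~\ref{rem-4-1}).

\begin{thm}\label{thm-2}
Let Assumption~\ref{ass-2} hold. There is a closed countable set $\mathcal E\subset\R$, depending only on $P^L$ and $P^R$, and a complex neighborhood $\Omega$ of $\R\setminus\mathcal E$ with the following property. For every $\chi\in C_c^\infty(\R^d)$, the operator $\chi(P-z)^{-1}\chi$ continues meromorphically from $\im z>0$ to $\Omega$.

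The real poles of these continuations are the eigenvalues of $P$ in $\R\setminus\mathcal E$. These have finite multiplicity and can accumulate only at $\mathcal E$. The operator $P$ has no singular continuous spectrum.
\end{thm}

\begin{defi}
A point of $\Omega$ is a resonance of $P$ if it is a pole of the continuation of $\chi(P-z)^{-1}\chi$ for some $\chi$.
\end{defi}

\begin{remark}
One cannot require $\mathcal E$ to be discrete. For $m=1$ and $P=-\Delta-\langle y\rangle^{-1}$, the resolvent has a branch point at each negative eigenvalue of $-\Delta_y-\langle y\rangle^{-1}$, and these accumulate at $0$.
\end{remark}

Our starting point is an idea of Kameoka and Nakamura \cite{KN}, which builds on \cite{N}. To define resonances for Wigner-von Neumann type potentials on the line, they distort the momentum by $\xi\mapsto\xi+\theta\sin(\pi\xi)$. Since the vector field is periodic, the distortion leaves the oscillating factor of the potential unchanged. We use distortions
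\[
(k,\eta)\longmapsto\bigl(k+\theta a(k),\ \eta+\theta b(k,\eta)\bigr),
\]
where $(k,\eta)$ is dual to $(x,y)$ and $a,b$ are periodic. Periodicity makes the bulk crystal invariant. The fact that $a$ does not depend on $\eta$ makes the defect analytic in $\theta$, although it does not decay in $x$.

The two components play different roles. The field $b$ moves the waves which leave the defect off the real axis. The field $a$ has to do the same for guided waves, and for bulk waves which travel parallel to the defect. For Theorem~\ref{thm-1} we take $a=0$ and show that all guided waves, including those embedded in the bulk continuum, lie on countably many analytic sheets for almost every $k$. For Theorem~\ref{thm-2} we show that a suitable $a$ exists at all but countably many energies. The delicate point there is that guided waves may accumulate at thresholds or lie on them.

Surface states of crystals were studied by Davies and Simon \cite{DS}. For guided waves in periodic media see \cite{KO}, \cite{Ku} and the references there. In a gap of the bulk spectrum the Bloch fibers along the defect have discrete spectrum, and Theorem~\ref{thm-1} follows from analytic perturbation theory. Inside the bulk spectrum, the results known to us on singular continuous spectrum concern a homogeneous background. Filonov and Klopp \cite{FK1}, \cite{FK2} proved absolute continuity in that case for defects decaying faster than any exponential; see also \cite{FS} and the recent paper \cite{BD}. The last step of our proof of Theorem~\ref{thm-1} follows the scheme of \cite{FK1}. Periodic layers in a homogeneous background, and their local perturbations, are treated in \cite{KL}, \cite{Ki}. To our knowledge Theorems~\ref{thm-1} and~\ref{thm-2} are new for a general periodic background, even for compactly supported cross sections in the plane.

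For perturbations decaying in all directions, G\'erard \cite{G} defined resonances by deforming the Brillouin zone, and \cite{DG} uses such deformations numerically. G\'erard and Nier \cite{GN1}, \cite{GN2} used stratifications of the Bloch variety to prove Mourre estimates for analytic fibers with locally discrete spectrum. The passage from a Mourre estimate to a spectral deformation appears in abstract form in \cite{EMR}. Our treatment of eigenvalues by the virial theorem is borrowed from the many-body theory \cite{FH}.

Section 2 sets up the distortion and a criterion for continuing the resolvent. Section 3 studies the fibers along the defect and proves Theorem~\ref{thm-1}. Section 4 proves Theorem~\ref{thm-2}.

\section{Periodic distortion along a defect}
We write $(\cdot,\cdot)$ for the unweighted $L^2$ product, linear in the second argument, and for the pairing of $H^1$ with $H^{-1}$. The norms of $H^{\pm1}$ are $\|\cdot\|_{\pm1}$. Set
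\[
L(z)=D\cdot GD+V-z\varepsilon:H^1\to H^{-1},
\]
so that $(P-z)^{-1}=L(z)^{-1}\varepsilon$. Under Assumption~\ref{ass-1}, the Bloch transform in $x$ writes $P$ and $L(z)$ as direct integrals over $k\in[0,2\pi]^m$. The fibers $P(k)$ and $L(k,z)$ act on the cylinder $\mathcal C=\T^m\times\R^n$, where $\T=\R/\Z$. They are obtained by replacing $D$ with $D+(k,0)$.

Let $\xi=(k,\eta)$. We call a real vector field
\[
v(\xi)=(a,b)=\sum_{\gamma\in\Z^d}v_\gamma e^{i\gamma\cdot\xi}
\]
\emph{admissible} if the sum is finite and $a$ depends on $k$ only. For small real $\theta$ define
\[
\Phi_\theta(\xi)=\xi+\theta v(\xi),\qquad
\widehat{U_\theta f}(\xi)=(\det\Phi_\theta'(\xi))^{1/2}\hat f(\Phi_\theta(\xi)).
\]
The operator $U_\theta$ is unitary on unweighted $L^2$, and it is bounded and strongly continuous on $H^{\pm1}$. We have $U_\theta DU_\theta^{-1}=D+\theta v(D)$. Since $v$ is periodic, $U_\theta$ commutes with $e^{2\pi i\gamma\cdot X}$, and hence with every bounded $\Z^d$-periodic function.

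Admissibility gives the factorization $U_\theta=U_\theta^\perp U_\theta^\parallel$, where the factors are associated with $(0,b)$ and $(a,0)$. The factor $U_\theta^\parallel$ commutes with every bounded function which is $\Z^m$-periodic in $x$. If $v=(0,b(\eta))$, then $U_\theta$ acts in $y$ alone and is also defined on $\mathcal C$.

\subsection{Analyticity of the coefficients}
Let $T_\gamma f=f(\cdot+\gamma)$ and $F_\theta=U_\theta FU_\theta^{-1}$.

\begin{lemma}\label{lem-an}
Let $v$ be admissible, and let $F$ be as in Assumption~\ref{ass-1} or~\ref{ass-2}. Then $F_\theta$ and $U_\theta\chi$, $\chi\in C_c^\infty$, extend to analytic families of bounded operators on $L^2$, for $\theta$ in a disc around $0$ independent of $\chi$. Moreover
\begin{equation}\label{eq-der}
F':=\partial_\theta F_\theta|_{\theta=0}
=i\sum_\gamma v_\gamma\cdot\Bigl(X+\frac\gamma2\Bigr)\bigl(F(X)-F(X+\gamma)\bigr)T_\gamma .
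\end{equation}
Under Assumption~\ref{ass-1} and for $v=(0,b(\eta))$, the same is true on $\mathcal C$.
\end{lemma}

\begin{proof}
We first treat $W\in\mathcal A(\R^q)$ and the distortion by a trigonometric polynomial field $v$ on $\R^q$. Write $\Phi_\theta(\xi)-\Phi_\theta(\xi')=\Psi(\xi-\xi')$ with the matrix
\[
\Psi=1+\theta\int_0^1v'(\xi'+t(\xi-\xi'))\,dt.
\]
After a linear change of the integration variable, the kernel of $W_\theta$ in the Fourier space is the oscillatory integral
\[
(2\pi)^{-q}\int e^{-i(\xi-\xi')\cdot X}\,
\frac{(\det\Phi'_\theta(\xi)\det\Phi'_\theta(\xi'))^{1/2}}{\det\Psi}\,W({}^t\Psi^{-1}X)\,dX .
\]
For small complex $\theta$ the point ${}^t\Psi^{-1}X$ stays in a smaller region $|\im z|<\frac K2\langle\re z\rangle$. There Cauchy's estimates give $|\partial^\nu W|\le C_\nu\langle X\rangle^{-|\nu|}$. So the amplitude is analytic in $\theta$, and all its derivatives in $(\xi,\xi',X)$ are bounded. By the Calder\'on-Vaillancourt theorem \cite{CV}, such an amplitude defines a bounded operator on $L^2$, with norm controlled by finitely many of these bounds. Hence $W_\theta$ is analytic. The bounds are uniform for the fields $b(k,\cdot)$, $k\in\R^m$. Thus $U_\theta W(y)U_\theta^{-1}=U_\theta^\perp W(y)(U_\theta^\perp)^{-1}$ is analytic for $W\in\mathcal A(\R^n)$ as well.

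Next let $\rho=e^{-\beta|X|}$, $\beta>0$. Taylor's formula gives
\[
U_\theta\rho=(\det\Phi_\theta'(D))^{1/2}\sum_\nu\frac{\theta^{|\nu|}}{\nu!}\,v(D)^\nu(-iX)^\nu\rho .
\]
Since $|X^\nu\rho|\le\nu!\,(d/\beta)^{|\nu|}$, the series converges in norm for small complex $\theta$. So $U_\theta\rho$ is analytic, and so is $\rho U_\theta^{-1}=(U_{\bar\theta}\rho)^*$. This proves the claims for $U_\theta\chi$ and for functions decaying exponentially in $X$. The same expansion in $\eta$ shows that $U_\theta^\perp\rho_1$ is analytic, where $\rho_1=e^{-\beta|y|}$.

Put $\sigma(t)=\frac12(1+\tanh t)$. Then $\sigma\in\mathcal A(\R)$ and $\sigma(t)-1_{t>0}=O(e^{-2|t|})$. Hence $F$ is a finite sum of terms of three kinds:
\begin{itemize}
\item a $\Z^d$-periodic function times an element of $\mathcal A(\R^n_y)$ or $\mathcal A(\R^d)$;
\item a function decaying exponentially in $X$;
\item $\rho_1Sg\rho_1$, where $g$ is bounded and $\Z^m$-periodic in $x$, and $S=1$ or $S=\sigma(x_1)$.
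\end{itemize}
The first two kinds have been treated. For the third we use
\[
U_\theta\rho_1Sg\rho_1U_\theta^{-1}
=(U_\theta^\perp\rho_1)\,\bigl(U_\theta^\parallel S(U_\theta^\parallel)^{-1}\bigr)\,g\,\bigl(\rho_1(U_\theta^\perp)^{-1}\bigr),
\]
in which each factor is analytic. On $\mathcal C$ the same arguments apply in the variable $y$.

Finally, on Schwartz functions we have $\partial_\theta U_\theta|_{\theta=0}=-iA$ with
\[
A=\tfrac12\bigl(v(D)\cdot X+X\cdot v(D)\bigr)=\sum_\gamma v_\gamma\cdot(X+\gamma/2)T_\gamma .
\]
Thus $F'=i[F,A]$, which is \eqref{eq-der}.
\end{proof}

It follows that
\[
L_\theta(z):=U_\theta L(z)U_\theta^{-1}=(D+\theta v(D))\cdot G_\theta(D+\theta v(D))+V_\theta-z\varepsilon_\theta
\]
is an analytic family of bounded operators $H^1\to H^{-1}$. For real $E$ its derivative at $\theta=0$ is the symmetric operator
\begin{equation}\label{eq-B}
B(E)=v(D)\cdot GD+D\cdot Gv(D)+D\cdot G'D+V'-E\varepsilon' .
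\end{equation}

Suppose that Assumption~\ref{ass-1} holds, and write $\gamma=(\gamma',\gamma'')\in\Z^m\times\Z^n$. Only terms with $\gamma''\ne0$ contribute to \eqref{eq-der}, and for these $v_\gamma=(0,b_\gamma)$. Therefore
\begin{equation}\label{eq-der2}
F'=i\sum_\gamma b_\gamma\cdot\Bigl(y+\frac{\gamma''}2\Bigr)\bigl(F(x,y)-F(x,y+\gamma'')\bigr)T_\gamma .
\end{equation}
The coefficients here are bounded and tend to zero as $|y|\to\infty$. On the fiber over $k$, the operator $T_\gamma$ acts as $e^{i\gamma'\cdot k}T_{(0,\gamma'')}$. So $B(E)$ is the direct integral of $B(k,E;a(k),b(k,\cdot))$, where for a vector $a\in\R^m$ and a field $b=b(\eta)$ we set
\begin{equation}\label{eq-Bk}
B(k,E;a,b)=a\cdot\nabla_kL(k,E)+\partial_\theta L_\theta(k,E)|_{\theta=0}.
\end{equation}
Here $L_\theta(k,z)$ is the distortion of $L(k,z)$ by $(0,b)$. It is jointly analytic in $(\theta,k,z)$. The operator \eqref{eq-Bk} is linear in $(a,b)$.

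\subsection{Positivity and continuation of the resolvent}
In this subsection $L$ is an elliptic operator of the above type at a real energy, on $\R^d$, $\mathcal C$ or $\T^d$. Let $B:H^1\to H^{-1}$ be bounded and symmetric.

\begin{defi}
We say that $B$ is \emph{essentially positive} for $L$ if there are $c,M>0$ and a finite rank operator $Q$ on $H^1$ such that
\begin{equation}\label{eq-pos}
(w,Bw)+M\|Lw\|_{-1}^2+M\|Qw\|_1^2\ge c\|w\|_1^2,\qquad w\in H^1 .
\end{equation}
We say that $B$ is \emph{positive} for $L$ if one can take $Q=0$.
\end{defi}

These are forms of the Mourre estimate. Both are stable, with uniform constants, under small norm perturbations of $B$ and $L$. Positivity is also preserved by convex combinations of operators $B$.

A \emph{Weyl sequence} is a sequence with $\|w_j\|_1=1$, $w_j\rightharpoonup0$ and $\|Lw_j\|_{-1}\to0$. It satisfies
\begin{equation}\label{eq-loc}
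w_j\to0\quad\text{in }H^1_{\rm loc}.
\end{equation}
Indeed, $w_j\to0$ in $L^2_{\rm loc}$ by Rellich's theorem. For real $\chi\in C_c^\infty$ we have $(\chi^2w_j,Lw_j)\to0$. In this expression every term other than $(\chi Dw_j,G\chi Dw_j)$ contains an undifferentiated $w_j$ on a compact set, so $\chi Dw_j\to0$. In particular there are no Weyl sequences on $\T^d$.

\begin{lemma}\label{lem-seq}
{\rm(i)} If $\liminf(w_j,Bw_j)>0$ for every Weyl sequence, then $B$ is essentially positive.

{\rm(ii)} If $B$ is essentially positive and $(u,Bu)>0$ for all $u\in\ker L\setminus\{0\}$, then $B$ is positive.
\end{lemma}

\begin{proof}
(i) Let $Q_j$ be finite rank orthogonal projections increasing to the identity of $H^1$. If \eqref{eq-pos} fails for $c=1/j$, $M=j$ and $Q=Q_j$, we get unit vectors $w_j$ with $Lw_j\to0$, $Q_jw_j\to0$ and $\limsup(w_j,Bw_j)\le0$. They form a Weyl sequence, contrary to the hypothesis.

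(ii) If $B$ is not positive, there are unit vectors with $Lw_j\to0$ and $\limsup(w_j,Bw_j)\le0$. We may assume $w_j\rightharpoonup u\in\ker L$. Applying \eqref{eq-pos} to $w_j-u$ gives
\[
\liminf(w_j,Bw_j)\ge(u,Bu)+c(1-\|u\|_1^2)>0,
\]
a contradiction.
\end{proof}

Let $\mathcal D$ be the set of finite sums of operators $D^\nu g(X)T_\gamma D^{\nu'}$ with $|\nu|,|\nu'|\le1$ and $g$ bounded. Let $\mathcal D_0$ be the subset for which all the $g$ tend to zero at infinity.

\begin{lemma}\label{lem-glue}
Let $\chi_\pm$ be smooth real functions with $\chi_+^2+\chi_-^2=1$ and $\nabla\chi_\pm\to0$ at infinity. Let $L_\pm,B_\pm\in\mathcal D$, with $B_\pm$ positive for $L_\pm$. If $(L-L_\pm)\chi_\pm$ and $(B-B_\pm)\chi_\pm$ belong to $\mathcal D_0$, then $B$ is essentially positive for $L$.
\end{lemma}

\begin{proof}
Let $w_j$ be a Weyl sequence. By \eqref{eq-loc}, operators in $\mathcal D_0$ map $w_j$ and $\chi_\pm w_j$ to sequences tending to zero in $H^{-1}$. The commutator of $\chi_\pm$ with an element of $\mathcal D$ lies in $\mathcal D_0$. Hence $L_\pm\chi_\pm w_j\to0$ and
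\[
(w_j,Bw_j)=\sum_\pm(\chi_\pm w_j,B_\pm\chi_\pm w_j)+o(1)\ge c\sum_\pm\|\chi_\pm w_j\|_1^2+o(1)=c+o(1).
\]
Now apply Lemma~\ref{lem-seq} (i).
\end{proof}

\begin{lemma}\label{lem-cont}
Let $E\in\R$, and suppose that $B(E)$ is essentially positive for $L(E)$. Then there are $\theta=-i\delta$, $\delta>0$, and a disc $\Omega$ centered at $E$ such that the following hold.
\begin{itemize}
\item[(i)] On $\Omega$, the family $L_\theta(z)$ is Fredholm of index $0$ and has a meromorphic inverse. For $\chi\in C_c^\infty(\R^d;\R)$ and $z\in\Omega$ with $\im z>0$,
\begin{equation}\label{eq-res}
\chi(P-z)^{-1}\chi=(U_{\bar\theta}\chi)^*L_\theta(z)^{-1}(U_\theta\chi)\,\varepsilon .
\end{equation}
\item[(ii)] $P$ has no singular continuous spectrum in $\Omega$. Its eigenvalues in $\Omega$ are the real poles of \eqref{eq-res} as $\chi$ varies. Each such eigenvalue $\lambda$ has finite multiplicity, and $\ker L_\theta(\lambda)\ne0$.
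\end{itemize}
The same is true for $P(k)$ if $B(k,E;0,b)$ is essentially positive for $L(k,E)$. In this case $\theta$ and $\Omega$ can be kept fixed when $k$ varies in a small neighborhood.
\end{lemma}

\begin{proof}
Let $0<\delta\le r$ be small, $\theta=-i\delta$, and
\[
\Omega'=\{z\mid|z-E|<r,\ \im z>-\delta r\}.
\]
For $z\in\Omega'$ we have $L_\theta(z)=L(E)-i\delta B(E)-(z-E)\varepsilon+O(\delta r)$. So $f=L_\theta(z)w$ satisfies
\[
\|L(E)w\|_{-1}\le\|f\|_{-1}+Cr\|w\|_1,\qquad
-\im(w,f)\ge\delta(w,B(E)w)-C\delta r\|w\|_1^2 .
\]
Inserting these in \eqref{eq-pos}, we obtain
\[
(c-C'r)\|w\|_1^2\le\delta^{-1}\|w\|_1\|f\|_{-1}+2M\|f\|_{-1}^2+M\|Qw\|_1^2 .
\]
Fix $r<c/C'$. Then $L_\theta(z)$ has finite dimensional kernel and closed range for all $z\in\Omega'$.

The operator $L(z)$ is invertible near $z_0=E+ir/2$. Choose $\delta$ so small that $L_{\theta'}(z)$ is invertible near $z_0$ for all complex $|\theta'|\le\delta$. Since $\Omega'$ is connected, $L_\theta(z)$ is Fredholm of index $0$ throughout $\Omega'$. By the analytic Fredholm theorem (see \cite{GS}), its inverse is meromorphic, with principal parts of finite rank. The identity \eqref{eq-res} holds for real $\theta$ and $z$ near $z_0$. It extends analytically to $\theta=-i\delta$, and then to $\Omega'\cap\{\im z>0\}$. Let $\Omega$ be the disc of radius $\delta r$. This proves (i).

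By Stone's formula, (i) implies that the spectrum in $\Omega$ is absolutely continuous outside a discrete set. Real poles of \eqref{eq-res} are simple since $P$ is self-adjoint, and the residue at $\lambda$ is $-\chi1_{\{\lambda\}}(P)\chi$. Its rank is at most that of the residue of $L_\theta(z)^{-1}$, which does not depend on $\chi$. This proves (ii).

The proof on $\mathcal C$ is identical, and all its estimates are stable under small changes of $k$.
\end{proof}

\section{Guided waves}
In this section Assumption~\ref{ass-1} is in force. The Bloch fibers of the bulk are
\[
h(\xi,E)=(D+\xi)\cdot G_{\rm b}(D+\xi)+V_{\rm b}-E\varepsilon_{\rm b}\qquad\text{on }\T^d .
\]
For an interface, $h$ denotes the direct sum $h_+\oplus h_-$ of the operators for the two crystals. Let $\mathcal V(\xi,E)\subset\R^m\times\R^n$ be the convex hull of the group velocities
\[
(\varphi,\nabla_\xi h(\xi,E)\varphi),\qquad\varphi\in\ker h(\xi,E),\quad(\varphi,\varepsilon_{\rm b}\varphi)=1 .
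\]
It is compact, and possibly empty. We define two sets of velocities along the defect:
\begin{align*}
\Gamma_0(k,E)&=\{p\in\R^m\mid(p,0)\in\mathcal V(k,\eta,E)\text{ for some }\eta\in\R^n\},\\
\Gamma_1(k,E)&=\{(u,\nabla_kL(k,E)u)\mid u\in\ker L(k,E),\ (u,\varepsilon u)=1\}.
\end{align*}
The first belongs to grazing bulk waves and the second to guided waves. The set of thresholds of $P(k)$ is $\mathcal T_k=\{E\mid\Gamma_0(k,E)\ne\emptyset\}$.

\subsection{Choice of the vector field}
\begin{lemma}\label{lem-field}
Fix $(k,E)$, and let $a\in\R^m$ satisfy $a\cdot p>0$ for all $p\in\Gamma_0(k,E)$. Then there is a real trigonometric polynomial $b(\eta)$, depending only on $k,E,a$ and the bulk, such that $B(k,E;a,b)$ is essentially positive for $L(k,E)$. If also $a\cdot p>0$ for all $p\in\Gamma_1(k,E)$, then it is positive.
\end{lemma}

\begin{proof}
Fix $\eta$. The compact convex set $\{(a\cdot p,p')\mid(p,p')\in\mathcal V(k,\eta,E)\}$ does not meet the ray $(-\infty,0]\times\{0\}$. By separation there are $t\ge0$ and $b_\eta\in\R^n$ with $t\,a\cdot p+b_\eta\cdot p'>0$ on $\mathcal V(k,\eta,E)$. After increasing $t$ slightly and dividing by it, we may take $t=1$. There are no Weyl sequences on $\T^d$, so Lemma~\ref{lem-seq} shows that $(a,b_\eta)\cdot\nabla_\xi h$ is positive for $h$ at $(k,\eta,E)$.

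This remains true at nearby points with the same $b_\eta$. Translation of $\eta$ by $2\pi\Z^n$ only conjugates $h$ by an exponential. Take a finite periodic partition of unity $\psi_i$ subordinate to these neighborhoods, and put $b=\sum_i\psi_ib_{\eta_i}$. By convexity, $(a,b(\eta))\cdot\nabla_\xi h$ is positive for $h$, uniformly in $\eta\in[0,2\pi]^n$. By stability we may replace the $\psi_i$ with real trigonometric polynomials.

Let $L_\pm$ and $B_\pm$ be the operators $L(k,E)$ and \eqref{eq-Bk} formed with the bulk coefficients; the two signs agree if there is only one crystal. Since $F'=0$ for periodic $F$, their Bloch fibers in $y$ are $h_\pm$ and $(a,b(\eta))\cdot\nabla_\xi h_\pm$. So $B_\pm$ is positive for $L_\pm$. If $n=1$, take $\chi_\pm(y)$ equal to $1$ for $\pm y\ge1$. If $n\ge2$, take $\chi_+=1$ and $\chi_-=0$. By \eqref{eq-B} and \eqref{eq-der2}, Lemma~\ref{lem-glue} applies. This proves the first claim.

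Now let $u\in\ker L(k,E)$. For real $\theta$ we have $L_\theta(k,E)U_\theta u=0$ and $(u,L(k,E)U_\theta u)=0$. Subtracting, dividing by $\theta$ and letting $\theta\to0$ gives the virial identity $(u,B(k,E;0,b)u)=0$. Hence
\[
(u,B(k,E;a,b)u)=a\cdot(u,\nabla_kL(k,E)u),
\]
and the second claim follows from Lemma~\ref{lem-seq} (ii).
\end{proof}

\subsection{Thresholds and eigenvalues of the fibers}
We call a subset of a Hilbert space \emph{$\sigma$-analytic} if it is the union of the images of countably many real analytic maps, each defined on a connected finite dimensional real analytic manifold. The zero set of a real analytic function on such a manifold is a countable union of connected analytic submanifolds (see \cite{BM}). So the class is stable under countable unions, finite products, analytic maps, and the imposition of real analytic equations.

A set of triples $(k,E,p)\in\R^m\times\R\times\R^m$ is called \emph{isotropic} if it is $\sigma$-analytic, with parametrizations satisfying $dE=p\cdot dk$. We put
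\[
\Lambda_l=\{(k,E,p)\mid p\in\Gamma_l(k,E)\},\qquad l=0,1 .
\]

\begin{lemma}\label{lem-ker}
Let $S(t)$ be a real analytic family of bounded operators between Hilbert spaces, with $t$ in an open subset of a Euclidean space. If each $S(t)$ has finite dimensional kernel and closed range, then $\{(t,u)\mid S(t)u=0\}$ is $\sigma$-analytic.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the range of $S(t_0)$. For $t$ near $t_0$, the operator $\Pi S(t)$ maps $(\ker S(t_0))^\perp$ isomorphically onto this range. So the solutions of $\Pi S(t)u=0$ are $u=R(t)u_0$, where $u_0\in\ker S(t_0)$ and $R(t)$ is analytic. It remains to impose the equation $\|S(t)R(t)u_0\|^2=0$, and to cover the parameter set by countably many such neighborhoods.
\end{proof}

\begin{lemma}\label{lem-sheet}
{\rm(i)} The set $\Lambda_0$ is isotropic, and $\mathcal T_k$ is countable for every $k$.

{\rm(ii)} For every $k$, the operator $P(k)$ has no singular continuous spectrum.

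{\rm(iii)} There are countably many real analytic functions $\tau_i$ on open balls of $\R^m$, and a null set $\mathcal N\subset\R^m$, with the following properties for $k\notin\mathcal N$. Every eigenvalue of $P(k)$ equals some $\tau_i(k)$. If $p\in\Gamma_0(k,E)$, then $(E,p)=(\tau_i(k),\nabla\tau_i(k))$ for some $i$. When $m=1$, the set $\mathcal N$ can be taken countable.
\end{lemma}

\begin{proof}
(i) Consider the tuples $(\xi,E,\varphi_0,\dots,\varphi_d)$ which satisfy
\begin{equation}\label{eq-tuple}
h(\xi,E)\varphi_j=0,\qquad\sum_j(\varphi_j,\varepsilon_{\rm b}\varphi_j)=1,\qquad\sum_j(\varphi_j,\nabla_\eta h\,\varphi_j)=0 .
\end{equation}
They form a $\sigma$-analytic set by Lemma~\ref{lem-ker}. By Carath\'eodory's theorem, $\Lambda_0$ is its image under $(k,E,p)$ with $p=\sum_j(\varphi_j,\nabla_kh\,\varphi_j)$. Differentiate the identity $\sum_j(\varphi_j,h\varphi_j)=0$ along a parametrization. The terms containing $d\varphi_j$ vanish, and we get $p\cdot dk-dE=0$. So $\Lambda_0$ is isotropic. If we impose the further equation $k=k_0$, we obtain countably many connected manifolds on which $dE=0$. Hence $\mathcal T_{k_0}$ is countable.

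(ii) If $E\notin\mathcal T_k$, Lemma~\ref{lem-field} applies with $a=0$. By Lemma~\ref{lem-cont} there is no singular continuous spectrum near $E$. So the singular continuous part of any spectral measure is carried by the countable set $\mathcal T_k$, and it vanishes.

(iii) Let $E_0\notin\mathcal T_{k_0}$. By Lemmas~\ref{lem-field} and~\ref{lem-cont}, there is a real neighborhood $O$ of $(k_0,E_0)$ on which $L_\theta(k,E)$ is an analytic Fredholm family. The set
\[
\mathcal Z=\{(k,E)\in O\mid L_\theta(k,E)u=0\text{ for some }u\text{ with }\|u\|_1^2=1\}
\]
is $\sigma$-analytic by Lemma~\ref{lem-ker}. For each $k$ it contains only countably many $E$, and these include all eigenvalues of $P(k)$ with $(k,E)\in O$. Countably many such sets $O$ cover $\{(k,E)\mid E\notin\mathcal T_k\}$. Thus every eigenvalue of every fiber lies in one of countably many sets $\mathcal Z$, or in the projection of $\Lambda_0$.

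Let $Y$ run over the manifolds which parametrize these sets $\mathcal Z$ and $\Lambda_0$. Let $\mathcal N$ be the union of the sets of critical values of the maps $k:Y\to\R^m$. It is null by Sard's theorem. If $m=1$, the critical set is a countable union of connected manifolds on which $dk=0$, so $\mathcal N$ is countable.

Near a regular point of $k$, the manifold $Y$ has analytic coordinates $(k,t)$ ranging over a product of balls. For fixed $k$, the continuous function $E$ takes only countably many values. So it does not depend on $t$, that is, $E=\tau(k)$ with $\tau$ analytic. If $Y$ parametrizes $\Lambda_0$, then $dE=p\cdot dk$ gives $p=\nabla\tau(k)$. Countably many such charts cover all the regular points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
Let $\mathcal F$ be the countable set of values of those $\tau_i$ which are constant. Let $I\subset\R\setminus\mathcal F$ be a Borel set of measure zero. If $\tau_i$ is not constant, then $\nabla\tau_i\ne0$ almost everywhere, and so $\tau_i^{-1}(I)$ is null. By Lemma~\ref{lem-sheet} (iii), for almost every $k$ the operator $P(k)$ has no eigenvalue in $I$. By Lemma~\ref{lem-sheet} (ii), $1_I(P(k))=0$ for such $k$. Hence $1_I(P)=0$. So the singular part of every spectral measure of $P$ is carried by the countable set $\mathcal F$.
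\end{proof}

\section{Junctions and impurities}
We now work under Assumption~\ref{ass-2}. Objects attached to $P^L$ and $P^R$ carry the superscript $\#\in\{L,R\}$. The two operators have the same bulk, and hence the same $\Gamma_0$. Set
\[
\Gamma(k,E)=\Gamma_0(k,E)\cup\Gamma_1^L(k,E)\cup\Gamma_1^R(k,E).
\]

\begin{lemma}\label{lem-count}
There is a countable set $\mathcal E_0\subset\R$ with the following property. For every $E\notin\mathcal E_0$ and every $k$, there is $a\in\R^m$ such that $a\cdot p>0$ for all $p\in\Gamma(k,E)$.
\end{lemma}

\begin{proof}
\emph{Case} (a). Apply Lemma~\ref{lem-sheet} to $P^L$ and $P^R$, and merge the two families $\tau_i$ and the two countable sets $\mathcal N$. We enlarge $\mathcal N$ twice. First we add the points where $\tau_i=\tau_j$ and $\tau_i'\ne\tau_j'$ for some $i,j$. These are isolated zeros of $\tau_i-\tau_j$, so there are countably many.

Next, for each $\tau=\tau_i$ and each $\#$, we add the points $k$ such that $\Gamma_1^\#(k,\tau(k))$ contains a number different from $\tau'(k)$. We claim that there are countably many of these too. Put $S(k)=L^\#(k,\tau(k))$. For each such $k$ there is $u_k\in\ker S(k)$ with $(u_k,S'(k)u_k)\ne0$. Suppose there were uncountably many. Since $\R\times H^1$ is separable, one of the pairs $(k,u_k)$ would be a limit of other pairs $(k_j,u_{k_j})$. But then
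\[
0=\Bigl(u_{k_j},\frac{S(k_j)-S(k)}{k_j-k}\,u_k\Bigr)\longrightarrow(u_k,S'(k)u_k),
\]
a contradiction. Note that this argument applies also when $\tau(k)$ is a threshold.

For $k$ outside the enlarged set $\mathcal N$, the set $\Gamma(k,E)$ is either empty or equal to $\{\tau_i'(k)\}$ for some $i$ with $E=\tau_i(k)$. Let $\mathcal E_0$ consist of the critical values of all the $\tau_i$, together with the thresholds and eigenvalues of $P^L(k)$ and $P^R(k)$ for $k\in\mathcal N$. This set is countable. If $E\notin\mathcal E_0$, then for every $k$ the set $\Gamma(k,E)$ is empty or consists of one nonzero number. So $a=1$ or $a=-1$ has the required property.

\emph{Case} (b). We drop the superscript $\#$ and first show that $\Lambda_1$ is isotropic. Fix $(k,E)$. By the hypothesis in (b) and the analytic Fredholm theorem, $\eta\mapsto h_\pm(k,\eta,E)^{-1}$ is meromorphic on $\C$. Its set of poles is $2\pi$-periodic. So there is a rational $\beta\in(0,\alpha)$ such that no pole satisfies $0<|\im\eta|\le\beta$.

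Let $L(k,E)u=0$, and let $L_\pm$, $\chi_\pm$ be as in the proof of Lemma~\ref{lem-field}. Since $J=0$, the distribution $f_\pm=L_\pm\chi_\pm u$ belongs to $e^{-\alpha\langle y\rangle}H^{-1}$. Its Bloch transform $\tilde f_\pm$ in $y$ is therefore holomorphic for $|\im\eta|<\alpha$. The Bloch transform of $\chi_\pm u$ is the meromorphic function $h_\pm^{-1}\tilde f_\pm$. It is locally square integrable on the real axis, so it has no real poles. Hence it is holomorphic near the strip $|\im\eta|\le\beta$, and the Paley-Wiener theorem gives $e^{\beta\langle y\rangle}u\in H^1$.

Consider $L^\beta(k,E)=e^{\beta\langle y\rangle}L(k,E)e^{-\beta\langle y\rangle}$. On $\operatorname{supp}\chi_\pm$ it agrees modulo $\mathcal D_0$ with the periodic operator whose Bloch fibers are $h_\pm(k,\eta\pm i\beta,E)$, $\eta\in\R$. This periodic operator is invertible. The proof of \eqref{eq-loc} and the localization in Lemma~\ref{lem-glue} then show that $L^\beta(k,E)$ has no Weyl sequence. So it has finite dimensional kernel and closed range. In particular $\ker L(k,E)$ is finite dimensional.

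For rational $\beta>0$, let $O_\beta$ be the open set of those $(k,E)$ at which $L^\beta$ has finite dimensional kernel and closed range. We have shown that
\[
\{(k,E,u)\mid L(k,E)u=0\}=\bigcup_\beta\bigl\{(k,E,e^{-\beta\langle y\rangle}w)\bigm|(k,E)\in O_\beta,\ L^\beta(k,E)w=0\bigr\}.
\]
This set is $\sigma$-analytic by Lemma~\ref{lem-ker}. We impose $(u,\varepsilon u)=1$ and differentiate $(u,L(k,E)u)=0$, as in Lemma~\ref{lem-sheet} (i). It follows that $\Lambda_1$ is isotropic.

Let $\mathcal E_0$ be the set of $E$ such that $0$ lies in the convex hull of $\Gamma(k,E)$ for some $k$. By Carath\'eodory's theorem, these are the values of $E$ on the $\sigma$-analytic set of tuples satisfying
\[
(k,E,p_j)\in\Lambda_0\cup\Lambda_1\quad(0\le j\le m),\qquad\sum_jr_j^2=1,\qquad\sum_jr_j^2p_j=0,
\]
with $r_j\in\R$. On its parametrizing manifolds we have $dE=p_j\cdot dk$ for every $j$. Hence $dE=\sum_jr_j^2p_j\cdot dk=0$, and $\mathcal E_0$ is countable.

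Finally, $\Gamma(k,E)$ is compact. For $\Gamma_1$ this holds because the kernel is finite dimensional. For $\Gamma_0$ it holds because the solutions of \eqref{eq-tuple} with $\eta\in[0,2\pi]$ form a compact set, by ellipticity. So for $E\notin\mathcal E_0$ the convex hull of $\Gamma(k,E)$ is strictly separated from $0$, which gives $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-2}]
Let $\mathcal E$ be the set of real $E$ for which no admissible field makes $B^\#(E)$ positive for $L^\#(E)$ for both values of $\#$. It depends only on $P^L$ and $P^R$, and it is closed by the stability of positivity.

We show that $\mathcal E\subset\mathcal E_0$. Let $E\notin\mathcal E_0$. For each $k$ choose $a_k$ by Lemma~\ref{lem-count}, and then $b_k(\eta)$ by Lemma~\ref{lem-field}. Since $b_k$ depends only on the bulk, $B^\#(k,E;a_k,b_k)$ is positive for $L^\#(k,E)$ for both values of $\#$. This persists at nearby $k$ with the same $(a_k,b_k)$, and it is invariant under translation of $k$ by $2\pi\Z^m$. Take a finite periodic partition of unity $\psi_i(k)$ subordinate to these neighborhoods, and put
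\[
v(k,\eta)=\sum_i\psi_i(k)\,\bigl(a_{k_i},b_{k_i}(\eta)\bigr).
\]By the linearity of \eqref{eq-Bk}, positivity holds for this field on every fiber, with uniform constants. It still holds when the $\psi_i$ are replaced by sufficiently close real trigonometric polynomials. Then $v$ is admissible. Integrating over $k$, we find that $B^\#(E)$ is positive for $L^\#(E)$. So $E\notin\mathcal E$, and $\mathcal E$ is countable.

Now fix $E\notin\mathcal E$ and a corresponding admissible field $v$. Let $\chi_\pm$ be smooth functions of $x_1/\langle X\rangle$ with $\chi_+^2+\chi_-^2=1$, such that $\pm x_1\ge-\langle X\rangle/2$ on $\operatorname{supp}\chi_\pm$. In case (a) we have $|y|\ge c|X|-C$ on $\operatorname{supp}\chi_+\cap\{x_1<0\}$, and in case (b) we have $F^L=F^R$. So in either case, within any fixed distance of $\operatorname{supp}\chi_+$,
\[
F-F^R=\sum_jt_jZ_j+O(e^{-\alpha'|X|})
\]
for some $\alpha'>0$. The $t_j$ are periodic and $|\nabla Z_j|\le C\langle X\rangle^{-1-\mu}$. By \eqref{eq-der} and \eqref{eq-B}, it follows that
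\[
(L(E)-L^R(E))\chi_+\in\mathcal D_0,\qquad(B(E)-B^R(E))\chi_+\in\mathcal D_0 .
\]
The same holds for $\chi_-$ and $P^L$. By Lemma~\ref{lem-glue}, $B(E)$ is essentially positive for $L(E)$. Lemma~\ref{lem-cont} now gives the continuation to a disc centered at $E$, together with the assertions on eigenvalues in that disc.

If two such discs meet, their intersection is convex and meets the upper half plane. So the continuations agree, and we take $\Omega$ to be the union of the discs. The singular continuous part of any spectral measure of $P$ is carried by the countable set $\mathcal E$, and hence vanishes.
\end{proof}

\begin{remark}\label{rem-4-1}
The last condition in case (b) can be checked by Thomas's argument \cite{T} when $N=1$ and $G$ is constant and rational. This covers a Schr\"odinger operator for a cubic crystal cut along any lattice plane. Write $Ge_d=c\,\omega$ with $\omega\in\Z^d$ and $c>0$, and choose a real $\eta_0$ with $\omega\cdot(k,\eta_0)=\pi$. At $\eta=\eta_0+it$, the eigenvalues of $(D+\xi)\cdot G(D+\xi)$ have imaginary parts of modulus at least $2\pi c|t|$. So $h_\pm(k,\eta,E)$ is invertible for large $t$, and hence for all $\eta$ outside a discrete set.
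\end{remark}

\begin{remark}
The alternative (a) or (b) is needed only for Lemma~\ref{lem-count} and for the treatment of the junction. For $m,n\ge2$, which requires $d\ge4$, we do not know whether Theorem~\ref{thm-2} holds for an impurity. What is missing is an analytic description of the guided waves which lie exactly on a threshold.
\end{remark}

\end{document}
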